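\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Distortion and Betti Numbers of the Johnson Filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated term $\J_k$ of the Johnson filtration is polynomially distorted in the Torelli group, with degree at least $2k-1$. In particular the distortion of the Johnson kernel is polynomial and at least cubic. On a fixed surface with one boundary component, the degree grows at least exponentially with $k$, and so does the exponential rate of the distortion in the mapping class group. As a by-product, the first Betti number of $\J_k$ is then at least doubly exponential in $k$.
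\end{abstract}

\maketitle

\section*{Introduction}

A mapping class that lies deep in the Johnson filtration can be measured with the generators of the mapping class group, with those of the Torelli group, or with those of the term of the filtration that contains it. Invariants of homology spheres show that these measurements disagree. The Casson invariant is a homomorphism on the Johnson kernel, whereas on the Torelli group its coboundary is a non-symmetric bilinear form \cite{Mo1,Pi}. It therefore grows quadratically along suitable commutators $[x^n,y^n]$, compare \cite{BFP1}. In this paper we study the size of this disagreement and its dependence on the depth.

Let $\Sigma$ be an oriented surface of genus $g\geq3$, either closed or with one boundary component. Denote by $\M$ its mapping class group, by $\T$ its Torelli group, which is finitely generated \cite{Jo1}, and by
\[
\T=\J_1\supset\J_2\supset\J_3\supset\cdots
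\]
the Johnson filtration. Thus $\J_2$ is the Johnson kernel. The group $\J_k$ contains the $k$-th term $\gamma_k\T$ of the lower central series. For finitely generated groups $N\subset G$, the \emph{distortion} is the function
\[
\Delta_N^G(n)=\max\{\,|x|_N : x\in N,\ |x|_G\leq n\,\},
\]
where $|\cdot|$ denotes word length.

Farb \cite[Problem 3.7]{Fa} raised the problem of finding the distortion of subgroups of $\M$ such as $\T$ and $\J_k$, and its behaviour as $k\to\infty$. Broaddus, Farb and Putman \cite{BFP2} proved that $\T$ is at least exponentially distorted in $\M$. For the deeper terms one first needs finite generation. Extending work of Ershov and He \cite{EH}, Church, Ershov and Putman \cite{CEP} proved that $\gamma_k\T$, and hence each subgroup of $\T$ containing it, is finitely generated for $k=2$, $g\geq4$ and for $k\geq3$, $g\geq 2k+1$. In this range the general estimate of \cite[\S2.3]{BFP2} only bounds $\Delta_{\J_k}^{\T}$ by an exponential. Our first two results determine the growth type.

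\begin{theorem}\label{thm upper}
If $\J_k$ is finitely generated, then its distortion in $\T$ is bounded by a polynomial. If $\gamma_k\T$ is finitely generated, then the same holds for every subgroup of $\T$ that contains $\gamma_k\T$.
\end{theorem}

\begin{theorem}\label{thm lower}
Let $k\geq2$ and let $N$ be a finitely generated group with $\gamma_k\T\subset N\subset\J_k$. Then $\Delta_N^{\T}(n)\succeq n^{2k-1}$.
\end{theorem}

So for $g\geq4$ the Johnson kernel is polynomially distorted in the Torelli group, and strictly more distorted than the Casson invariant indicates.

The exponent $2k-1$ comes from the abelian quotient $\J_k/\J_{2k}$, see \cite{Mo2}. For $k=2$ and closed surfaces of large genus, this quotient and the Casson invariant account for the whole rational abelianization \cite{DHP,MSS}. One might therefore expect the degree of distortion to be linear in $k$, and the first Betti number $b_1(\J_k)$ to be exponential in $k$. Our main result shows that both expectations are off by at least one exponential.

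\begin{theorem}\label{thm deep}
Suppose that $\Sigma$ has one boundary component, and fix a finite generating set of $\M$. There is a constant $c>0$ such that, for all sufficiently large $k$:
\begin{enumerate}
\item $b_1(\J_k)\geq\exp(e^{ck})$.
\item If $\J_k$ is finitely generated, then $\Delta_{\J_k}^{\T}(n)\succeq n^{e^{ck}}$.
\item If $\J_k$ is finitely generated, then $\Delta_{\J_k}^{\M}(n)\succeq \exp(e^{ck}n)$.
\end{enumerate}
\end{theorem}

In (1) the value $b_1=\infty$ is allowed. It follows that every generating set of $\J_k$, such as the explicit ones asked for in \cite[\S5]{Ma}, has at least doubly exponentially many elements. We do not determine the exact degrees, we do not prove finite generation outside the range of \cite{CEP}, and our proof of Theorem \ref{thm deep} does not apply to closed surfaces.

The upper bound uses conjugation by one mapping class to shorten elements of a nilpotent quotient of $\T$ to logarithmic length. Such shortcuts go back to \cite{LMR}. We combine them with the method of \cite[\S2.3]{BFP2} and with Gromov's way of filling loops in solvable Lie groups \cite{Gr}. Theorem \ref{thm deep} is a count in the style of Golod and Shafarevich \cite{GS}. The point-pushing subgroup supplies a very large number of homology classes, and we show that the rest of $\J_k$ is too small to kill them.

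The paper is organized as follows. In Section \ref{sec filtration} we collect the facts we need on the Johnson filtration and on surface groups. In Section \ref{sec bounds} we prove Theorem \ref{thm lower} and reduce Theorem \ref{thm upper} to a technical proposition on nilpotent quotients. Section \ref{sec deep} contains the proof of Theorem \ref{thm deep}. The proof of the technical proposition occupies Section \ref{sec technical}.

\subsection*{General conventions}
We always assume $g\geq3$. The lower central series starts with $\gamma_1G=G$, and iterated commutators are left-normed. We write $f\succeq f'$ if $f(n)\geq\varepsilon f'(n)$ for some $\varepsilon>0$ and all large $n$; the constant $\varepsilon$ may depend on $k$. Lie algebras and vector spaces are real. We use the Malcev correspondence for finitely generated nilpotent groups. It takes normal subgroups to ideals, commutator subgroups to brackets, and Hirsch length to dimension.

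\section{The Johnson filtration}\label{sec filtration}

\subsection{The filtration and a hyperbolic mapping class}\label{subsec phi}

If $\Sigma$ has a boundary component, $\J_k$ is the kernel of the action of $\M$ on $\pi_1\Sigma/\gamma_{k+1}\pi_1\Sigma$. If $\Sigma$ is closed, it is the kernel of the outer action. In both cases $[\J_i,\J_j]\subset\J_{i+j}$. Capping the boundary is surjective on Torelli groups and respects the filtrations.

Let $H=\HH_1(\Sigma;\R)$. Fix a mapping class $\phi$ that acts on the homology of each of the $g$ handles by the matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Its eigenvalues on $H$ are $\lambda>1$ and $\lambda^{-1}$, each with multiplicity $g$. By Johnson \cite{Jo3}, $\HH_1(\T;\R)$ is equivariantly a quotient of $\wedge^3H$. Hence:

\begin{lemma}\label{lem hyperbolic}
The eigenvalues of conjugation by $\phi$ on $\HH_1(\T;\R)$ belong to $\{\lambda^{\pm1},\lambda^{\pm3}\}$. None of them has modulus one.
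\end{lemma}

\subsection{The Lie algebra of the surface group}\label{subsec lie}

Let $\pi$ be the fundamental group of the closed surface of genus $g$. Put
\[
L_i=(\gamma_i\pi/\gamma_{i+1}\pi)\otimes\R,\qquad L=\bigoplus_{i\geq1}L_i,\qquad p_i=\dim L_i .
\]
We use three known facts.
\begin{enumerate}
\item[(L1)] The groups $\gamma_i\pi/\gamma_{i+1}\pi$ are free abelian. The Lie algebra $L$ is the quotient of the free Lie algebra on $H$ by the single relation $\omega=\sum[a_j,b_j]$, and $\prod_i(1-t^i)^{p_i}=1-2gt+t^2$ \cite{La}.
\item[(L2)] The centre of $L$ is trivial \cite{As,AK}.
\item[(L3)] The Malcev Lie algebra of $\pi/\gamma_{n+1}\pi$ is isomorphic to $L/L_{>n}$. This follows from the formality of the surface \cite{DGMS}.
\end{enumerate}

Define $\rho>1$ by $\rho+\rho^{-1}=2g$. Taking logarithms in (L1) gives $\sum_{d\mid i}d\,p_d=\rho^i+\rho^{-i}$, so that
\begin{equation}\label{eq p}
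p_i=\rho^i/i+O(\rho^{i/2}).
\end{equation}
Let $\mathrm{Der}_i$ be the space of derivations of $L$ that raise the degree by $i$. By (L2) it contains $L_i$ as the subspace of inner derivations. Put $o_i=\dim(\mathrm{Der}_i/L_i)$.

\begin{lemma}\label{lem outer}
We have $o_i=O(\rho^i/i^2)$. In particular there is an integer $\kappa$ such that $\sum_{i\geq\kappa}o_i\rho^{-i}<1$.
\end{lemma}

\begin{proof}
The space $\mathrm{Der}_i$ is the kernel of the map
\[
L_{i+1}^{2g}\longrightarrow L_{i+2},\qquad (x_j,y_j)\longmapsto\sum_j\big([x_j,b_j]+[a_j,y_j]\big).
\]
This map is onto because $L$ is generated by $L_1$. Hence $o_i=2gp_{i+1}-p_{i+2}-p_i$. Since $2g\rho=\rho^2+1$, equation \eqref{eq p} gives
\[
o_i=\rho^i\left(\frac{\rho^2}{(i+1)(i+2)}-\frac1{i(i+1)}\right)+O(\rho^{i/2}).\qedhere
\]
\end{proof}

\section{Polynomial bounds}\label{sec bounds}

\subsection{From homomorphisms to lower bounds}

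The following principle is standard for nilpotent groups, compare \cite{Os}.

\begin{lemma}\label{lem hom}
Let $N\subset G$ be finitely generated groups with $\gamma_\ell G\subset N$. Suppose that a homomorphism $\psi:N\to\R$ does not vanish on $\gamma_\ell G$, but vanishes on some later term of the lower central series. Then $\Delta_N^G(n)\succeq n^\ell$.
\end{lemma}

\begin{proof}
After increasing $\ell$ we may assume that $\psi(\gamma_{\ell+1}G)=0$. Modulo $\gamma_{\ell+1}G$, the $\ell$-fold commutator is multilinear and its values generate $\gamma_\ell G$. So there are $x_1,\dots,x_\ell\in G$ with $\psi([x_1,\dots,x_\ell])\neq0$, and
\[
\psi([x_1^n,\dots,x_\ell^n])=n^\ell\,\psi([x_1,\dots,x_\ell]).
\]
The commutator on the left has length $O(n)$ in $G$, and $|\psi|$ is bounded by a multiple of $|\cdot|_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lower}]
Suppose first that $\Sigma$ is closed. View it as the boundary of a handlebody with fundamental group $F=\langle x_1,\dots,x_g\rangle$, a quotient of $\pi$. The elements of the Torelli group, relative to a disc, that extend over the handlebody induce all of the group $IA$ of automorphisms of $F$ acting trivially on homology (\cite{Lu} and \cite[\S\S1.2, 2.3]{Pi}).

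For $w\in F'=\langle x_2,x_3\rangle$, let $\alpha_w\in IA$ send $x_1$ to $wx_1w^{-1}$ and fix the other generators. The map $w\mapsto\alpha_w$ is an anti-homomorphism. Choose $w\in\gamma_{2k-1}F'\setminus\gamma_{2k}F'$. Then $\alpha_w$ lies in $\gamma_{2k-1}IA$, so it is induced by some $f\in\gamma_{2k-1}\T$.

We claim that $f$ has infinite order modulo $\J_{2k}$. Otherwise $\alpha_{w^m}$ acts on $F/\gamma_{2k+1}F$ as conjugation by an element $z$, for some $m\geq1$. This $z$ commutes with $x_2$ and $x_3$ modulo $\gamma_{2k+1}F$. No non-zero element of a free Lie ring commutes with two distinct generators, so $z\in\gamma_{2k}F$, and conjugation by $z$ is trivial on $F/\gamma_{2k+1}F$. But $[w^m,x_1]\notin\gamma_{2k+1}F$, a contradiction.

Since $\J_k/\J_{2k}$ is abelian, there is a homomorphism $\psi:\J_k/\J_{2k}\to\R$ with $\psi(f)\neq0$. It vanishes on $\gamma_{2k}\T$ but not on $\gamma_{2k-1}\T$, so Lemma \ref{lem hom} applies to its restriction to $N$. If $\Sigma$ has a boundary component, compose $\psi$ with the capping map.
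\end{proof}

\subsection{The upper bound}

The following result is proved in Section \ref{sec technical}.

\begin{proposition}\label{prop technical}
Let $G$ be a finitely generated group and let $N$ be a finitely generated normal subgroup with nilpotent quotient $Q$. Suppose that an automorphism $\phi$ of $G$ satisfies $\phi(N)=N$ and has no complex eigenvalue of modulus one on $\HH_1(Q;\R)$. Then $\Delta_N^G$ is bounded by a polynomial.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm upper}]
The groups $\J_k$ and $\gamma_k\T$ are normal in $\M$, and the quotients of $\T$ by them are nilpotent. By Lemma \ref{lem hyperbolic}, Proposition \ref{prop technical} applies to each of them as soon as it is finitely generated.

Suppose now that $\gamma_k\T$ is finitely generated and that $\gamma_k\T\subset N\subset\T$. Let $x\in N$ have length $n$ in $\T$. Subgroups of finitely generated nilpotent groups are finitely generated and at most polynomially distorted \cite{Os}. Hence there is $y\in N$ with $|y|_N\leq n^{O(1)}$ and $y^{-1}x\in\gamma_k\T$. The element $y^{-1}x$ has polynomial length in $\T$, hence in $\gamma_k\T$, hence in $N$.
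\end{proof}

\section{The deep terms of the filtration}\label{sec deep}

In this section $\Sigma$ has one boundary component and $k\geq3$.

\subsection{Weights and point-pushing}

Let $V$ be a finite-dimensional space on which $\phi$ acts with eigenvalues in $\lambda^{\Z}$. A vector has \emph{weight} $a$ if it lies in the generalized eigenspace $V^a$ of $\lambda^a$. For $s\geq1$ put
\[
\chi_s(V)=\sum_a s^a\dim V^a .
\]
This is additive in exact sequences and multiplicative under tensor products, and $\chi_1=\dim$. If $\phi$ acts by a Lie algebra automorphism, weights add under brackets. The weights of $L_i$ lie in $[-i,i]$ and have the parity of $i$. Their multiplicities are symmetric under $a\mapsto-a$, because $\phi$ is conjugate to its inverse in $\mathrm{Sp}(H)$.

Let $A_i$ be the group of automorphisms of $\pi$ that act trivially on $\pi/\gamma_{i+1}\pi$. As usual $[A_i,A_j]\subset A_{i+j}$, and the Johnson homomorphism embeds $A_i/A_{i+1}$ equivariantly as a discrete subgroup of $\mathrm{Der}_i$. Let $P_i\subset A_i$ be the group of conjugations by elements of $\gamma_i\pi$. By (L1) and (L2), $P_1\cap A_i=P_i$ and $P_i/P_j\cong\gamma_i\pi/\gamma_j\pi$ for $i\leq j$.

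Capping the boundary by a disc with a base point gives a homomorphism $\M\to\mathrm{Aut}\,\pi$. Let $N_k\subset A_k$ be the image of $\J_k$. The image of $\T$ contains the point-pushing subgroup $P_1$. Consequently
\begin{equation}\label{eq push}
\text{the image of }\gamma_i\T\text{ contains }P_i\qquad\text{for all }i .
\end{equation}
In particular $P_k\subset N_k$. For $i\geq k$ put
\[
E_i=E_i(k)=\Big(\big((N_k\cap A_i)/(N_k\cap A_{i+1})\big)\otimes\R\Big)\Big/L_i\ \subset\ \mathrm{Der}_i/L_i .
\]
Then $\dim E_i\leq o_i$, the weights of $E_i$ are at most $i+2$, and $E_i(k)\subset E_i(k')$ for $k'\leq k$.

For $n\geq k$ let $\fn=\fn(n)$ be the Malcev Lie algebra of the finitely generated nilpotent group $N_k/(N_k\cap A_{n+1})$. The subgroups $N_k\cap A_i$ define a filtration
\[
\fn=\fn_k\supset\dots\supset\fn_{n+1}=0,\qquad[\fn_i,\fn_j]\subset\fn_{i+j}.
\]
The subgroups $P_i$ define ideals $\fp_i\subset\fn_i$. We write $\fp=\fp_k$ and $\fm(n)=\fn/\fp$. All of these are preserved by $\phi$, and the graded pieces of $\fm(n)$ are $E_k,\dots,E_n$. The space $\HH_1(\fn)=\fn/[\fn,\fn]$ is a quotient of $\HH_1(\J_k;\R)$.

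For $k\leq i\leq n$, lift a basis of weight vectors of $E_i$ to weight vectors in $\fn_i$. We call these lifts the \emph{outer vectors of degree $i$}. Together they project to a basis of $\fm(n)$.

\subsection{A gap in the growth rate}

By Lemma \ref{lem outer}, the outer part is smaller than the inner part by a factor of order $1/i$. We show that a single finite Betti number improves this to an exponential factor.

\begin{lemma}\label{lem gap}
Suppose that $b_1(\J_{k_0})<\infty$ for some $k_0\geq\max(\kappa,3)$. Then there are $t_0\in(\rho^{-1},1)$ and $C>0$ such that
\[
\dim E_i(k)\leq C\,t_0^{-i}\qquad\text{for all }i\geq k\geq k_0 .
\]
\end{lemma}

\begin{proof}
It is enough to treat $k=k_0$. The dimensions of the spaces $\HH_1(\fm(n))$ are non-decreasing and bounded by $b_1(\J_{k_0})$. So there is an $n_0$ such that $\HH_1(\fm(n))\to\HH_1(\fm(n_0))$ is an isomorphism for all $n\geq n_0$. As $\fm(n)$ is nilpotent, it is then generated by the outer vectors of degree at most $n_0$. It is therefore spanned by the left-normed brackets of such vectors that have total degree at most $n$.

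The polynomial $f(t)=\sum_{k_0\leq i\leq n_0}t^i\dim E_i$ satisfies $f(\rho^{-1})<1$ by Lemma \ref{lem outer}. Choose $t_0\in(\rho^{-1},1)$ with $f(t_0)<1$. Words in our generators, counted by total degree, have generating series $1/(1-f(t))$. Hence
\[
\dim E_n\leq\dim\fm(n)\leq \frac{t_0^{-n}}{1-f(t_0)}\qquad(n\geq n_0).\qedhere
\]
\end{proof}

\subsection{Counting homology classes}

Let $V_n$ be the image of $\fp$ in $\HH_1(\fn(n))$. Let $W_j$ be the degree $j$ part of the abelianization of the ideal $L_{\geq k}$. The spaces $V_j$, $W_j$ and $E_j$ are understood to be zero for $j<k$.

\begin{lemma}\label{lem count}
For all $n$ and all $s\geq1$ we have $\dim V_n\leq\sum_{j\leq n}\dim W_j$ and
\[
\chi_s(V_n)\geq\sum_{j\leq n}\chi_s(W_j)-\sum_{i+j\leq n}\chi_s(E_i)\big(\chi_s(W_j)+\chi_s(E_j)\big).
\]
\end{lemma}

\begin{proof}
We may assume $n\geq k$. Filter $\fp/[\fp,\fp]$ by the images of the ideals $\fp_j$. For $j\leq n$ there is a natural, hence equivariant, surjection from $W_j$ onto the $j$-th graded piece. By (L3), $\fp\cong L_{\geq k}/L_{>n}$, so these surjections are isomorphisms for dimension reasons. This proves the first assertion.

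Lift a basis of weight vectors of each $W_j$ to weight vectors in $\fp_j$, and call these the \emph{inner vectors of degree $j$}. Since $[\fp,\fp]$ is an ideal of $\fn$, the quotient $[\fn,\fn]/[\fp,\fp]$ is spanned by the brackets of an outer vector with an inner or an outer vector. Such a bracket vanishes if the two degrees add up to more than $n$. So $\chi_s([\fn,\fn]/[\fp,\fp])$ is at most the double sum in the statement. Finally, the kernel of the surjection $\fp/[\fp,\fp]\to V_n$ is an invariant subspace of $[\fn,\fn]/[\fp,\fp]$.
\end{proof}

To estimate $W_j$, let $\overline U$ be the enveloping algebra of the finite-dimensional graded Lie algebra $L/L_{\geq k}$, and put
\[
W(s,t)=\sum_j\chi_s(W_j)t^j,\qquad E(s,t)=\sum_j\chi_s(E_j)t^j,\qquad u(s,t)=\sum_j\chi_s(\overline U_j)t^j .
\]
By the Poincar\'e--Birkhoff--Witt theorem, the last series converges for $0<t<1/s$, and
\begin{equation}\label{eq pbw}
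\log u(s,t)=\sum_{i<k}\ \sum_{m\geq1}\chi_{s^m}(L_i)\,\frac{t^{im}}m .
\end{equation}

\begin{lemma}\label{lem W}
Let $s\geq1$ and $\rho^{-1}<t<1/s$. Then $\delta=2gt-1-t^2$ is positive, and
\[
\delta\,u(s,t)\leq W(s,t)\leq 2g\,u(s,t).
\]
Moreover, for every odd $j<k$,
\[
\log u(1,t)\geq p_jt^j,\qquad \log\frac{u(s,t)}{u(1,t)}\geq\Big(\frac{s+s^{-1}}2-1\Big)p_jt^j .
\]
\end{lemma}

\begin{proof}
We have $\delta=(\rho t-1)(1-t/\rho)>0$. Let $U$ be the enveloping algebra of $L$. The presentation in (L1) gives an $\mathrm{Sp}(H)$-equivariant exact sequence of graded modules
\[
U\otimes\R\omega\longrightarrow U\otimes H\longrightarrow U\longrightarrow\R\longrightarrow0 .
\]
The algebra $U$ is free over the enveloping algebra of $L_{\geq k}$, and its coinvariants are $\overline U$. Hence $W_j$ is the middle homology of a complex
\[
\overline U_{j-2}\otimes\R\omega\longrightarrow\overline U_{j-1}\otimes H\longrightarrow\overline U_j .
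\]
Here $\omega$ has weight $0$ and $\chi_s(H)=g(s+s^{-1})$. Applying $\chi_s$ and summing over $j$, we get
\[
\big(g(s+s^{-1})t-1-t^2\big)u(s,t)\leq W(s,t)\leq g(s+s^{-1})t\,u(s,t),
\]
which implies the first two inequalities.

By the symmetry of the weights, $\chi_{s^m}(L_i)\geq p_i$ for all $i$ and $m$. For odd $j$ the weight $0$ does not occur in $L_j$, so $\chi_s(L_j)\geq\frac12(s+s^{-1})p_j$. The last two inequalities follow by keeping only the term $i=j$, $m=1$ in \eqref{eq pbw} and in the difference of its values at $s$ and at $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm deep}}

If $b_1(\J_k)=\infty$ for all $k\geq\max(\kappa,3)$, then none of these groups is finitely generated and there is nothing to prove. Otherwise Lemma \ref{lem gap} provides $k_0$, $t_0$ and $C$. Fix $t$ and $s$, independent of $k$, with
\[
\rho^{-1}<t<st<t_0 .
\]
For $\sigma\in\{1,s\}$ and $k\geq k_0$ we have
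\[
E(\sigma,t)\leq Cs^2\sum_{i\geq k}(st/t_0)^i,
\]
which is at most $\frac12$ for large $k$.

Let $j$ be the odd number among $k-1$ and $k-2$. Since $\rho t>1$, equation \eqref{eq p} gives a constant $c_0>0$ with
\begin{equation}\label{eq growth}
p_jt^j\geq e^{c_0k}\qquad\text{for large }k .
\end{equation}
In particular $W(\sigma,t)\geq1$ for large $k$, by Lemma \ref{lem W}. Multiply the inequalities of Lemma \ref{lem count} by $(1-t)t^n$ and sum over $n$. This gives
\begin{align}
(1-t)\sum_n t^n\dim V_n&\leq W(1,t),\label{eq sumupper}\\
(1-t)\sum_n t^n\chi_\sigma(V_n)&\geq W(\sigma,t)\big(1-E(\sigma,t)\big)-E(\sigma,t)^2\geq\tfrac14W(\sigma,t).\label{eq sumlower}
\end{align}
We show that any $c\in(0,c_0)$ has the required properties.

\smallskip
(1) We have $\dim V_n\leq b_1(\J_k)$ for all $n$. So \eqref{eq sumlower} with $\sigma=1$, Lemma \ref{lem W} and \eqref{eq growth} give
\[
b_1(\J_k)\geq\tfrac14W(1,t)\geq\tfrac{\delta}{4}\exp(e^{c_0k}).
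\]

\smallskip
Assume from now on that $\J_k$ is finitely generated. Each $V_n$ is a subquotient of the finite-dimensional space $\HH_1(\J_k;\R)$, so there is a largest weight $w$ that occurs in some $V_n$. Then $\chi_s(V_n)\leq s^w\dim V_n$ for all $n$. Comparing \eqref{eq sumupper} with \eqref{eq sumlower} for $\sigma=s$, we find
\[
s^w\geq\frac{W(s,t)}{4W(1,t)}\geq\frac{\delta}{8g}\,\frac{u(s,t)}{u(1,t)} .
\]
By Lemma \ref{lem W} and \eqref{eq growth}, there is $\varepsilon>0$, independent of $k$, such that
\[
w\geq\varepsilon e^{c_0k}>k\qquad\text{for large }k .
\]
Fix $n$ such that the weight $w$ occurs in $V_n$. Necessarily $w\leq n$.

\smallskip
(2) The graded pieces of $\fp/\fp_w$ are $L_k,\dots,L_{w-1}$, and their weights are smaller than $w$. Hence $\fp_w$, and with it $P_w$, has non-zero image in $\HH_1(\fn)$. By \eqref{eq push}, a suitable linear form on $\HH_1(\fn)$ defines a homomorphism $\J_k\to\R$ that does not vanish on $\gamma_w\T$. It vanishes on $\gamma_{n+1}\T$, whose image lies in $A_{n+1}$. Lemma \ref{lem hom} shows that $\Delta_{\J_k}^{\T}(m)\succeq m^w$.

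\smallskip
(3) We argue as in \cite[\S2.2]{BFP2}. Since $\lambda^w$ is an eigenvalue of $\phi$ on $\HH_1(\J_k;\R)$, there are a homomorphism $\psi:\J_k\to\R$ and an element $y\in\J_k$ such that
\[
\psi(\phi^my\phi^{-m})=\lambda^{wm}\psi(y)\neq0\qquad\text{for all }m\geq0 .
\]
The length of $\phi^my\phi^{-m}$ in $\M$ is at most $2m|\phi|_{\M}+|y|_{\M}$. Therefore
\[
\Delta_{\J_k}^{\M}(m)\succeq\exp\Big(\frac{w\log\lambda}{2|\phi|_{\M}}\,m\Big).
\]
As $\phi$ does not depend on $k$, this finishes the proof. \qed

\section{Kernels of nilpotent quotients}\label{sec technical}

It remains to prove Proposition \ref{prop technical}. The preimage in $G$ of the torsion subgroup of $Q$ is $\phi$-invariant and contains $N$ with finite index. We may therefore assume that $Q$ is torsion free. Then $Q$ is a cocompact lattice in a simply connected nilpotent Lie group $R$ with Lie algebra $\fr$, and $\phi$ acts on $R$ and on $\fr$. We use exponential coordinates on $R$, in which the group operations are polynomial, and we fix a norm on $\fr$. Let $z$ act as $\phi$ and put
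\[
\Gamma=G\rtimes\langle z\rangle,\qquad P=Q\rtimes\langle z\rangle=\Gamma/N,\qquad S=R\rtimes\langle z\rangle .
\]

\subsection{Polynomial coordinates}

Let $\fr^+$ and $\fr^-$ be the expanding and the contracting subspaces of $\phi$ in $\fr$.

\begin{lemma}\label{lem coordinates}
There are vectors $Z_1,\dots,Z_e\in\fr^+\cup\fr^-$ and polynomial functions $a_i:R\to\R$ such that
\[
q=\exp(a_1(q)Z_1)\cdots\exp(a_e(q)Z_e)\qquad\text{for all }q\in R .
\]
\end{lemma}

\begin{proof}
By hypothesis $\fr^+\cup\fr^-$ spans $\fr/[\fr,\fr]$, so it generates $\fr$. Choose brackets $Y_j=[X_{j,1},\dots,X_{j,\ell_j}]$, $1\leq j\leq d$, of vectors in $\fr^+\cup\fr^-$, such that for each $\ell$ those of length $\ell$ form a basis of $\gamma_\ell\fr/\gamma_{\ell+1}\fr$. The group commutator
\[
y_j(\tau)=[\exp(\tau X_{j,1}),\exp X_{j,2},\dots,\exp X_{j,\ell_j}]
\]
is congruent to $\exp(\tau Y_j)$ modulo $\gamma_{\ell_j+1}R$. So the coefficient of $Y_j$ in $\log(y_1(\tau_1)\cdots y_d(\tau_d))$ is $\tau_j$ plus a polynomial in those $\tau_i$ for which $\ell_i<\ell_j$. It follows that $(\tau_j)\mapsto y_1(\tau_1)\cdots y_d(\tau_d)$ is a bijection $\R^d\to R$ with polynomial inverse. Expanding the commutators gives the required product.
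\end{proof}

\subsection{Words of logarithmic length}

Let $x=x_1\cdots x_n\in N$, where $n\geq2$ and the $x_j$ belong to a fixed finite symmetric generating set of $G$. In what follows, ``fixed'' sets and all constants are independent of $x$ and $n$.

Let $\bar x_j$ and $q_j$ be the images in $Q$ of $x_j$ and of $x_1\cdots x_j$, with $q_0=1$. Define a loop $q:[0,n]\to R$ by
\[
q(\tau)=q_{j-1}\exp\big((\tau-j+1)\log\bar x_j\big),\qquad j-1\leq\tau\leq j .
\]
By the Baker--Campbell--Hausdorff formula, its coordinates and their derivatives are bounded by $n^{O(1)}$.

Put $\epsilon_i=1$ if $Z_i\in\fr^-$ and $\epsilon_i=-1$ otherwise. There is an integer $m=O(\log n)$ such that all the vectors
\[
v_i(\tau)=\phi^{\epsilon_im}\big(a_i(q(\tau))Z_i\big)
\]
have norm at most $1$. By Lemma \ref{lem coordinates},
\[
q(\tau)=\prod_{i=1}^e z^{-\epsilon_im}\exp(v_i(\tau))\,z^{\epsilon_im}\qquad\text{in }S .
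\]
This is a product of $D=e(2m+1)=O(\log n)$ factors from the fixed compact set
\[
\Omega=\{z,z^{-1}\}\cup\{\exp v:\|v\|\leq1\}.
\]
Let $r_h(\tau)$ be the product of the first $h$ factors, so that $r_0(\tau)=1$ and $r_D(\tau)=q(\tau)$.

\begin{lemma}\label{lem slow}
There is a positive integer $T\leq n^{O(1)}$ such that $r_h(\tau)^{-1}r_h(\tau')\in\Omega$ for all $h$, whenever $|\tau-\tau'|\leq1/T$.
\end{lemma}

\begin{proof}
We have $r_h(\tau)=u_h(\tau)z^{m_h}$, where $m_h$ is independent of $\tau$, $|m_h|\leq m$, and $u_h(\tau)$ is an initial segment of the product in Lemma \ref{lem coordinates} for $q(\tau)$. Hence
\[
r_h(\tau)^{-1}r_h(\tau')=\phi^{-m_h}\big(u_h(\tau)^{-1}u_h(\tau')\big).
\]
The logarithm of $u_h(\tau)^{-1}u_h(\tau')$ has norm at most $n^{O(1)}|\tau-\tau'|$, and the operator norm of $\phi^{-m_h}$ on $\fr$ is at most $n^{O(1)}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop technical}}

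Fix a compact set $K\subset R$ with $1\in K$ and $R=QK$. Then $S=PK$. For each $r\in S$ choose $\lfloor r\rfloor\in P$ with $r\in\lfloor r\rfloor K$, and with $\lfloor r\rfloor=r$ if $r\in P$. If $r^{-1}r'\in\Omega$, then $\lfloor r\rfloor^{-1}\lfloor r'\rfloor$ lies in the fixed finite set $P\cap K\Omega K^{-1}$. Fix also a set-theoretic section $p\mapsto\widetilde p$ of $\Gamma\to P$ with $\widetilde1=1$.

For $\tau\in\frac1T\Z\cap[0,n]$, let $\eta_h(\tau)$ be the lift of $\lfloor r_{h-1}(\tau)\rfloor^{-1}\lfloor r_h(\tau)\rfloor$ given by the section, and put
\[
g_h(\tau)=\eta_1(\tau)\cdots\eta_h(\tau).
\]
This is a lift of $\lfloor r_h(\tau)\rfloor$. Since $q(0)=q(n)$, we have $g_D(0)=g_D(n)$.

For $\tau<n$ write $\tau'=\tau+1/T$. We now choose lifts $\xi_h(\tau)\in\Gamma$ of the elements $\lfloor r_h(\tau)\rfloor^{-1}\lfloor r_h(\tau')\rfloor$. For $h<D$ we use the section, so $\xi_0(\tau)=1$. For $h=D$ we work on each interval $[j-1,j]$ separately. There the elements $q_{j-1}^{-1}\lfloor q(\tau)\rfloor$ lie in a fixed finite subset of $P$. Lift them to elements $\theta_j(\tau)$, taking $\theta_j(j)=x_j$ and using the section for $\tau<j$. In particular $\theta_j(j-1)=1$. Put
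\[
\xi_D(\tau)=\theta_j(\tau)^{-1}\theta_j(\tau')\qquad(j-1\leq\tau<j).
\]
The product of all the $\xi_D(\tau)$, in increasing order of $\tau$, is then $x$.

By Lemma \ref{lem slow}, all the elements $\eta_h(\tau)$ and $\xi_h(\tau)$ belong to a fixed finite symmetric subset $\Xi$ of $\Gamma$. Since $N$ is finitely generated and normal in $\Gamma$, there is a constant $B\geq1$ with two properties: conjugation by an element of $\Xi$ multiplies $|\cdot|_N$ by at most $B$, and every element of $N\cap\Xi^4$ has length at most $B$ in $N$.

Consider the elements
\[
c_h(\tau)=g_h(\tau)\,\xi_h(\tau)\,g_h(\tau')^{-1}\in N .
\]
We have $c_0(\tau)=1$ and
\[
c_h(\tau)c_{h-1}(\tau)^{-1}=g_{h-1}(\tau)\,\Big(\eta_h(\tau)\xi_h(\tau)\eta_h(\tau')^{-1}\xi_{h-1}(\tau)^{-1}\Big)\,g_{h-1}(\tau)^{-1}.
\]
The middle factor lies in $N\cap\Xi^4$, so the right-hand side has length at most $B^h$ in $N$. Hence $|c_D(\tau)|_N\leq DB^D$. The product of the $nT$ elements $c_D(\tau)$ telescopes to $g_D(0)\,x\,g_D(0)^{-1}$. Conjugating back, we obtain
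\[
|x|_N\leq nT\,D\,B^{2D}.
\]
Since $T\leq n^{O(1)}$ and $D=O(\log n)$, this is bounded by a polynomial in $n$. \qed

\end{document}
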